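\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\rC}{\mathrm{C}}
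\newcommand{\ran}{\operatorname{ran}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Semigroup truncations and Olsen's problem]{Semigroup truncations and Olsen's problem on compact perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1977, Olsen asked whether every Hilbert space operator $T$ has a compact perturbation $T+K$ such that the norm of $p(T+K)$ equals the essential norm of $p(T)$ for every polynomial $p$. We show that the answer is negative, even up to a multiplicative constant. The counterexample is assembled from finite-dimensional truncations of regular representations of semigroups of dyadic rationals. Combined with a coaction of $\bN$, such truncations also yield an affirmative answer for a large class of operators with circular symmetry. Finally, when $K$ may depend on $p$, we show that it exists unless the essential norm of $p(T)$ is the modulus of a critical value of $p$.
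\end{abstract}

\maketitle

\section{Introduction}

A recurring task in operator theory is to decide how much of the behaviour of an operator modulo the compacts can be reproduced exactly by one of its compact perturbations. Let $\fH$ be a separable infinite-dimensional Hilbert space. Given $T\in B(\fH)$, we write $\dot T$ for its image in the Calkin algebra and $\|T\|_e=\|\dot T\|$ for its essential norm. If $p$ is a polynomial and $K$ is compact, then $\|p(T+K)\|\geq \|p(T)\|_e$. Olsen proved that if $p(T)$ is compact, then $p(T+K)=0$ for a suitable $K$ \cite{olsen1971}, and she later asked whether the lower bound can always be attained \cite{olsen1977}. The problem comes in two forms.

\begin{question}\label{Q:all}
Given $T\in B(\fH)$, is there a compact operator $K$ such that $\|p(T+K)\|=\|p(T)\|_e$ for every polynomial $p$?
\end{question}

\begin{question}\label{Q:one}
Given $T\in B(\fH)$ and a polynomial $p$, is there a compact operator $K$ such that $\|p(T+K)\|=\|p(T)\|_e$?
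\end{question}

A perturbation as in Question \ref{Q:all} will be called \emph{optimal}. Special classes of operators were treated in \cite{olsen1977,CLSW1977}. A single perturbation can be made to serve all polynomials of degree one \cite{CSSW1977}, and monomials were studied in \cite{AP1977,SW1983,LS2012semi}. The most general result known to us is due to Loring and Shulman \cite{LS2012}. They answered Question \ref{Q:one} affirmatively whenever the spectral radius of $p(\dot T)$ is smaller than its norm, which covers an open dense set of operators. To our knowledge, both questions have remained open.

We draw on an idea of Clou\^atre and Dor-On \cite{CD}, developed for the study of residual finite-dimensionality. If each element of a semigroup has finitely many divisors, then the regular representation can be truncated to finite-dimensional co-invariant subspaces \cite[Proposition 4.1]{CD}. A coaction transports these truncations to any representation of a graded operator algebra, and the original representation is then recovered by means of a character \cite[Theorem 4.6]{CD}. We will see that these truncations bear on Question \ref{Q:all} in both directions.

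The paper is arranged as follows. Section \ref{S:prelim} collects what we need about truncations, along with a method for lifting an element of the Calkin algebra by approaching it along a path. In Section \ref{S:example} we consider the non-negative dyadic rationals. This semigroup is an increasing union of semigroups with finitely many divisors, but it does not share this property. The truncations attached to the subsemigroups fit together modulo compact operators, and a dimension count shows that they cannot be made to fit together exactly. This settles Question \ref{Q:all} (see Theorem \ref{T:example}).

\begin{theorem}\label{T:mainA}
There is a quasinilpotent block-diagonal operator $T\in B(\fH)$ with the following property. For every compact operator $K$ and every $C>0$, there is a polynomial $p$ such that
\[
\|p(T+K)\|>C\,\|p(T)\|_e.
\]
\end{theorem}

The dimension count is a non-selfadjoint relative of the obstruction to lifting a UHF algebra from the Calkin algebra \cite{thayer1976,PP1978}. Two further points are needed here. The obstruction has to be detected by a commutative subalgebra, with no reference to adjoints, and this subalgebra has to be generated by one element.

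In Section \ref{S:coaction} we turn to the semigroup $\bN=\{0,1,2,\ldots\}$, for which the full mechanism of \cite{CD} is available. It produces perturbations that are optimal up to rotations by the unit circle $\bT$ (see Theorem \ref{T:coaction}).

\begin{theorem}\label{T:mainB}
Let $T\in B(\fH)$. Assume that $\dot T$ is not quasinilpotent, or that $T^*T+TT^*$ is not Fredholm. Then, there is a compact operator $K$ such that
\[
\|p(T+K)\|\leq \max_{\zeta\in \bT}\|p(\zeta T)\|_e
\]
for every polynomial $p$.
\end{theorem}

The hypothesis holds for every operator of the form $T\oplus 0$ with an infinite-dimensional zero summand. The perturbation is optimal whenever $\|p(\zeta T)\|_e$ is independent of $\zeta$ for each $p$, and it always satisfies $\|(T+K)^n\|=\|T^n\|_e$ for all $n$. (We claim no novelty for this last consequence when $\dot T$ is not quasinilpotent; see \cite{SW1983,LS2012} for earlier work on powers.) The maximum over $\bT$ cannot be omitted, as is seen by adding the identity to the operator from Theorem \ref{T:mainA}.

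Finally, in Section \ref{S:single} we apply the same lifting method to Question \ref{Q:one} (see Theorem \ref{T:single}).

\begin{theorem}\label{T:mainC}
Let $T\in B(\fH)$ and let $p$ be a non-constant polynomial. Assume that there is no point $\lambda$ in the essential spectrum of $T$ with
\[
p'(\lambda)=0 \quad\text{and}\quad |p(\lambda)|=\|p(T)\|_e>0.
\]
Then, there is a compact operator $K$ such that $\|p(T+K)\|=\|p(T)\|_e$.
\end{theorem}

This extends the result of Loring and Shulman quoted above. For a polynomial of degree $d$, it leaves at most $d-1$ exceptional values of $\|p(T)\|_e$. We do not settle Question \ref{Q:one} at these values.

\section{Truncations and lifts}\label{S:prelim}

This section contains the two tools used in the rest of the paper. Throughout, $\fK$ denotes the ideal of compact operators and $\fQ=B(\fH)/\fK$ is the Calkin algebra. A \emph{lift} of $t\in \fQ$ is an operator $X$ with $\dot X=t$.

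\subsection{Truncated regular representations}\label{SS:trunc}

Let $P\subset [0,\infty)$ be an additive semigroup containing $0$. Its regular representation on $\ell^2(P)$ is given by $\lambda_a\delta_x=\delta_{a+x}$. For $c>0$, the subspace $\ell^2(P\cap [0,c))$ is invariant for every $\lambda_a^*$. Hence, the compressions of the operators $\lambda_a$ to this subspace form a representation of $P$, which we call a \emph{truncation}. When $P=\bN$, these compressions are the powers of a nilpotent Jordan block.

The truncations for $\bN$ asymptotically contain the character $\lambda_1\mapsto 1$ as a direct summand. We need a continuous version of this fact. Let $e$ denote the projection of $\ell^2(\bN)$ onto $\bC\delta_0$, and let $e^\perp=I-e$.

\begin{lemma}\label{L:shift}
There is a norm-continuous path $(R_s)_{s\geq 0}$ of nilpotent contractions on $\ell^2(\bN)$ such that $R_0=0$, each $R_s$ is supported on $\ell^2(\{0,\ldots,\lceil s\rceil\})$, and
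\[
\lim_{s\to\infty}\|R_s-e-e^\perp R_se^\perp\|=0.
\]
\end{lemma}
\begin{proof}
Put $\omega_j(s)=\min\{1,\max\{0,s-j\}\}$ and define $S_s\delta_j=\omega_j(s)\delta_{j+1}$ for $j\in\bN$. This path of nilpotent contractions interpolates between the truncations of $\lambda_1$. The vector
\[
v_s=\delta_0+\sum_{j\in\bN}\omega_j(s)\delta_{j+1}
\]
satisfies $S_sv_s=v_s-\delta_0$ and $\|v_s\|^2\geq s$. Thus, the unit vector $w_s=v_s/\|v_s\|$ satisfies $\|S_sw_s-w_s\|\to 0$. Because $S_s$ is a contraction, we also have
\[
\|S_s^*w_s-w_s\|^2\leq 2-2\re\langle S_sw_s,w_s\rangle\to 0.
\]
Let $u_s$ be the self-adjoint unitary which fixes $w_s+\delta_0$ and equals $-I$ on the orthogonal complement of that vector. It depends continuously on $s$ and interchanges $w_s$ and $\delta_0$. The operators $R_s=u_sS_su_s$ are as required.
\end{proof}

\subsection{Lifting along paths}\label{SS:paths}

The use of quasi-central approximate units to adjust norms goes back to Akemann and Pedersen \cite{AP1977} and was developed further in \cite{LS2012semi}. The next lemma is a version of this technique. We also use a theorem of Olsen and Pedersen \cite{OP1989}: an element $x$ of a quotient of a $\rC^*$-algebra with $x^N=0$ has a preimage whose $N$-th power vanishes.

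\begin{lemma}\label{L:glue}
Let $y:[0,1]\to \fQ$ be continuous and let $X$ be a lift of $y(0)$. Then, there is a bounded sequence $(X_k)$ of lifts of $y(1)$ such that
\[
\limsup_k\|X_k-X\|\leq \max_s\|y(s)-y(0)\|
\]
and
\[
\limsup_k\|p(X_k)\|\leq \max\left\{\|p(X)\|,\ \max_s\|p(y(s))\|\right\}
\]
for every polynomial $p$. If $X^N=0$ and $y(s)^N=0$ for all $s$, then we may also arrange that $X_k^N=0$ for all $k$.
\end{lemma}
\begin{proof}
Let $\fB\subset B(\fH)$ be a separable unital $\rC^*$-algebra containing $\fK$, $X$ and lifts of all values of $y$. Let $(h_k)$ be an approximate unit of positive contractions for $\fK$ which is quasi-central for $\fB$ \cite{AP1977,arveson1977}. Put
\[
\fD=\ell^\infty(B(\fH))/c_0(\fK).
\]
For $f\in \rC([0,1])$ and $b\in\fB$, the commutators of $f(I-h_k)$ with $b$ are compact and tend to $0$. Hence, there is a unital $*$-homomorphism $\Phi:\rC([0,1],\fB)\to\fD$ sending $f\otimes b$ to the class of $(f(I-h_k)b)_k$.

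If $f(0)=0$ and $b$ is compact, then $f(I-h_k)b\to 0$. Therefore, $\Phi$ factors through the quotient by $\rC_0((0,1],\fK)$. This quotient is the $\rC^*$-algebra of pairs $(b,\gamma)$, where $b\in\fB$ and $\gamma:[0,1]\to\fB/\fK$ is continuous with $\gamma(0)=\dot b$. Since $f(I-h_k)-f(1)I$ is compact, each term of a sequence representing $\Phi(b,\gamma)$ is a lift of $\gamma(1)$.

Let $(X_k)$ represent $\Phi(X,y)$. The constant sequence $(X)$ represents the image of the pair consisting of $X$ and the constant path $y(0)$. Both estimates now follow from the contractivity of $\Phi$. For the last assertion, note that $\Phi(X,y)^N=0$ and choose $(X_k)$ using the theorem of Olsen and Pedersen.
\end{proof}

We will apply this repeatedly, according to the following scheme.

\begin{lemma}\label{L:iterate}
Let $y:[0,\infty)\to\fQ$ be continuous with $\lim_{s\to\infty}y(s)=t$, and let $\G\subset B(\fH)$ contain a lift of $y(0)$. Assume that, whenever $a<b$ and $X\in\G$ is a lift of $y(a)$, there is a sequence $(X_k)$ in $\G$ of lifts of $y(b)$ with
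\[
\limsup_k\|X_k-X\|\leq \max_{a\leq s\leq b}\|y(s)-y(a)\|.
\]
Then, $t$ has a lift in the norm closure of $\G$.
\end{lemma}
\begin{proof}
Choose $0<s_1<s_2<\cdots$ tending to infinity such that $\|y(s)-t\|\leq 2^{-j}$ for $s\geq s_j$. Inductively, we find lifts $Y_j\in\G$ of $y(s_j)$ with $\|Y_{j+1}-Y_j\|\leq 3\cdot 2^{-j}$. Their limit is a lift of $t$.
\end{proof}

\section{An operator without optimal compact perturbations}\label{S:example}

In this section we answer Question \ref{Q:all}. For $k\in\bN$, consider the semigroup $P_k=2^{-k}\bN$ and the space $\fH_k=\ell^2(P_k\cap[0,1))$, which has dimension $2^k$. Let
\[
\fH=\fH_0\oplus\fH_2\oplus\fH_4\oplus\cdots.
\]
For $m\in\bN$, let $V_m\in B(\fH)$ be the block-diagonal operator which acts on $\fH_k$ as the truncation of $\lambda_{2^{-m}}$ if $k\geq m$, and as zero if $k<m$. The operators $V_m$ are commuting contractions satisfying $V_m^{2^m}=0$, and $V_{m+1}^2-V_m$ has finite rank. Thus, the elements $v_m=\dot V_m$ satisfy
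\begin{equation}\label{Eq:roots}
v_0=0 \quad\text{and}\quad v_{m+1}^2=v_m, \quad m\in\bN.
\end{equation}
Observe that $V_m$ is a direct sum of Jordan blocks of size $2^m$ and of the zero operator on a space of dimension
\[
r_m=\sum_{k<m,\ k \text{ even}}2^k.
\]
Our first task is to see how much of the number $r_m$ survives a compact perturbation.

\begin{lemma}\label{L:count}
Let $m\geq 1$ and $n=2^m$. Let $X$ be a lift of $v_m$ with $X^n=0$, and put $Y=X^{n/2}$. Then, the number
\[
D=\dim(\ker Y/\ran Y)
\]
is finite, and $r_m$ is congruent modulo $n$ to an integer of absolute value at most $D$.
\end{lemma}
\begin{proof}
The operator $Y$ is a lift of $v_1$ with $Y^2=0$, and $V_1V_1^*+V_1^*V_1-I$ has finite rank. Hence, $YV_1^*+V_1^*Y$ is a compact perturbation of the identity which maps $\ker Y$ into $\ran Y\subset\ker Y$. Its restriction to $\ker Y$ is Fredholm, so that $D$ is finite.

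The rest of the argument is algebraic. A linear map with finite-dimensional kernel and cokernel has an index, given by the difference of these dimensions. The index is additive for compositions and for short exact sequences.

View $\fH$ as a module over $\Lambda=\bC[z]/(z^n)$, with $z$ acting as $X$. Every $\Lambda$-module is an algebraic direct sum of cyclic modules; this is Pr\"ufer's theorem for modules of bounded order over a principal ideal domain \cite{kaplansky}. A cyclic summand of dimension $j$ contributes $\min\{j,n-j\}$ to $D$. Therefore, $\fH=F\oplus M$, where $F$ is free and $M$ is a finite direct sum of cyclic modules whose dimensions $j_1,\ldots,j_l$ satisfy
\[
\sum_{i=1}^l\min\{j_i,n-j_i\}=D.
\]
Each $j_i$ is congruent modulo $n$ to $\pm\min\{j_i,n-j_i\}$. It thus suffices to prove that $r_m\equiv\dim M$ modulo $n$.

Let $\fE\subset\fH$ be the closed span of the basis vectors $\delta_x\in\fH_k$ with $k\geq m$ and $x<2^{-m}$. Identify $\Lambda\otimes\fE$ with $\fE^n$, and define a module map $W:\Lambda\otimes \fE\to\fH$ by
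\[
W\left(\sum_{i=0}^{n-1}z^i\otimes\xi_i\right)=\sum_{i=0}^{n-1}X^i\xi_i.
\]
With $V_m$ in place of $X$, this formula defines an isometry whose range has codimension $r_m$. Since $X-V_m$ is compact, we infer that $\ind W=-r_m$. Composing $W$ with the projection onto $F$ along $M$, we obtain a map $W':\Lambda\otimes\fE\to F$ between free modules with
\[
\ind W'=\dim M-r_m.
\]

Filter both free modules by the ranges of the powers of $z$. By freeness, the $n$ maps induced by $W'$ on the successive quotients are all isomorphic to one linear map $W_0$. At one end of the filtration, the cokernel of $W_0$ is a quotient of that of $W'$. At the other end, the kernel of $W_0$ is contained in that of $W'$. Hence $W_0$ has an index, and $\ind W'=n\ind W_0$. This completes the proof.
\end{proof}

If the relations \eqref{Eq:roots} could be lifted, then the number $D$ would be the same at all levels. This leads to a contradiction.

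\begin{proposition}\label{P:nolift}
There is no sequence $(X_m)_{m\in\bN}$ in $B(\fH)$ such that $X_0=0$ and, for every $m$, we have $\dot X_m=v_m$ and $X_{m+1}^2=X_m$.
\end{proposition}
\begin{proof}
Assume otherwise. For $m\geq 1$ we have $X_m^{2^m}=0$ and $X_m^{2^{m-1}}=X_1$. By Lemma \ref{L:count}, the distance from $r_m$ to $2^m\bZ$ is at most the finite number $\dim(\ker X_1/\ran X_1)$, which does not depend on $m$. For even $m$, however, we have $r_m=(2^m-1)/3$, and this distance equals $r_m$.
\end{proof}

Next, we capture all of the elements $v_m$ with a single generator.

\begin{lemma}\label{L:generator}
There is a summable sequence $(\eps_m)_{m\geq1}$ of positive numbers such that the closed algebra generated by $t=\sum_{m\geq 1}\eps_mv_m$ contains every $v_m$.
\end{lemma}
\begin{proof}
Put $\eps_1=1$, and assume that $\eps_1,\ldots,\eps_m$ have been chosen. By \eqref{Eq:roots}, the element $t_m=\sum_{j=1}^m\eps_jv_j$ equals $f_m(v_m)$, where
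\[
f_m(z)=\sum_{j=1}^m\eps_jz^{2^{m-j}}.
\]
Since $f_m(0)=0$ and $f_m'(0)=\eps_m\neq 0$, there is a polynomial $g_m$ without constant term such that $g_m(f_m(z))\equiv z$ modulo $z^{2^m}$. Thus $g_m(t_m)=v_m$. Choose $\eta_m>0$ such that $\|g_m(a)-v_m\|\leq 4^{-m}$ whenever $a\in \fQ$ and $\|a-t_m\|\leq\eta_m$, and set
\[
\eps_{m+1}=\min_{1\leq j\leq m}2^{j-m-1}\eta_j.
\]

The resulting sequence is summable, and $\|t-t_m\|\leq\eta_m$ for every $m$. For $1\leq j\leq m$ we have $v_j=v_m^{2^{m-j}}$, whence
\[
\|g_m(t)^{2^{m-j}}-v_j\|\leq(1+4^{-m})^{2^m}-1.
\]
The right-hand side tends to $0$ as $m\to\infty$.
\end{proof}

We can now prove the main result of the paper.\begin{theorem}\label{T:example}
With $(\eps_m)$ as in Lemma \ref{L:generator}, the operator $T=\sum_{m\geq1}\eps_mV_m$ is block-diagonal and quasinilpotent. There is no compact operator $K$ and constant $C>0$ such that
\[
\|p(T+K)\|\leq C\|p(T)\|_e
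\]
for every polynomial $p$.
\end{theorem}
\begin{proof}
The operator $T$ is block-diagonal by construction. It is quasinilpotent because it is a norm-convergent sum of commuting nilpotent operators.

Assume that $K$ and $C$ exist. Let $\A\subset\fQ$ be the closed unital algebra generated by $t=\dot T$. The map $p(t)\mapsto p(T+K)$ extends to a bounded homomorphism $\theta:\A\to B(\fH)$. By continuity, $\theta(a)$ is a lift of $a$ for every $a\in\A$. Lemma \ref{L:generator} allows us to define $X_m=\theta(v_m)$, and these operators contradict Proposition \ref{P:nolift}.
\end{proof}

\section{Constructing optimal perturbations via a semigroup coaction}\label{S:coaction}

Our aim in this section is to prove Theorem \ref{T:mainB}. Fix $t\in\fQ$, let $\rho$ be its spectral radius, and define
\[
\|p\|_\circ=\max_{\zeta\in\bT}\|p(\zeta t)\|
\]
for every polynomial $p$.

\begin{definition}
An element $x$ of a unital $\rC^*$-algebra is \emph{dominated} if $\|p(x)\|\leq\|p\|_\circ$ for every polynomial $p$. It is \emph{strictly dominated} if $x/r$ is dominated for some $0<r<1$.
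\end{definition}

The first statement below reflects the fact that $z\mapsto z\otimes\lambda_1$ is a coaction of $\bN$ on the operator algebra generated by $\bigoplus_{\zeta\in\bT}\zeta t$. Compare \cite[Section 5.2]{CD}.

\begin{lemma}\label{L:dominated}
Let $x$ be dominated, let $p=\sum_na_nz^n$ be a polynomial, and put $\mu(p)=\|p\|_\circ-|a_0|\geq 0$. The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item If $R$ is a contraction on a Hilbert space, then $x\otimes R$ is dominated.
\item For $0<r<1$, we have $\|p(rx)\|\leq\|p\|_\circ-\frac{1-r}{1+r}\mu(p)$.
\item For $n\geq1$, we have $|a_n|\|t^n\|\leq4\mu(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $U$ is a unitary dilation of $R$, then
\[
\|p(x\otimes R)\|\leq\|p(x\otimes U)\|\leq\max_{\zeta\in\bT}\|p(\zeta x)\|\leq\|p\|_\circ.
\]

(ii) The Poisson kernel $k_r$ is bounded below by $\gamma=(1-r)/(1+r)$. Integrating against normalized Lebesgue measure, we find
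\[
p(rx)=\gamma a_0+\int_\bT(k_r(\zeta)-\gamma)p(\zeta x)\,d\zeta,
\]
and this has norm at most $\gamma|a_0|+(1-\gamma)\|p\|_\circ$.

(iii) We may assume that $a_0\geq0$. Given a state $\phi$ on $\fQ$, the polynomial $\zeta\mapsto\|p\|_\circ-\phi(p(\zeta t))$ has non-negative real part on $\bT$ and constant term $\mu(p)$. Carath\'eodory's inequality gives $|a_n\phi(t^n)|\leq2\mu(p)$. Finally, the norm is at most twice the numerical radius.
\end{proof}

Lemma \ref{L:glue} controls one polynomial at a time. The next fact upgrades this to control of all polynomials at once.

\begin{lemma}\label{L:open}
Let $(X_k)$ be a bounded sequence in $B(\fH)$ such that $\limsup_k\|p(X_k)\|\leq\|p\|_\circ$ for every polynomial $p$. Assume that $\rho>0$, or that there is $N\geq 1$ with $t^{N-1}\neq0$ and $X_k^N=0$ for all $k$. Then, given $0<r<1$, the operator $rX_k$ is dominated for all large $k$.
\end{lemma}
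\begin{proof}
We first claim that there are $C>0$ and $0<\sigma<1$ such that
\begin{equation}\label{Eq:tail}
r^n\|X_k^n\|\leq C\sigma^n\|t^n\|, \quad n\in\bN
\end{equation}
for all large $k$. This is clear in the nilpotent case. If $\rho>0$, choose $\rho'>\rho$ such that $\sigma=r\rho'/\rho<1$, and choose $l$ with $\|t^l\|<(\rho')^l$. For large $k$ we have $\|X_k^l\|\leq(\rho')^l$, so that $\|X_k^n\|\leq C(\rho')^n$ for all $n$, with $C$ independent of $k$. Since $\|t^n\|\geq\rho^n$, the claim follows.

Assume that the conclusion fails. After passing to a subsequence on which \eqref{Eq:tail} holds, we find polynomials $p_k=\alpha_k+q_k$, with $\alpha_k\geq0$ and $q_k(0)=0$, such that $\|p_k(rX_k)\|>\|p_k\|_\circ$. If $\mu(p_k)=0$, then $q_k(rX_k)=0$ by Lemma \ref{L:dominated}(iii) and \eqref{Eq:tail}, which is impossible. Hence, we may normalize so that $\|p_k\|_\circ=\alpha_k+1$. Write $q_k=\sum_{n\geq1}a_{k,n}z^n$, and note that $|a_{k,n}|\|t^n\|\leq4$. Passing to a further subsequence, we may assume that $(a_{k,n}\|t^n\|)_k$ converges for each $n$, and that $(\alpha_k)$ converges in $[0,\infty]$.

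Let $\gamma=(1-r)/(1+r)$ and $\eta=\gamma/4$. By \eqref{Eq:tail}, there is $j$ such that
\[
\|q_k(rX_k)-q_j(rX_k)\|\leq\eta \quad\text{and}\quad \alpha_k\geq\alpha_j-\eta
\]
for all large $k$. For any operator $Y$, the function $\alpha\mapsto\|\alpha I+Y\|-\alpha$ is non-increasing and $2$-Lipschitz on the real line. Thus, for large $k$ we find
\[
1<\|p_k(rX_k)\|-\alpha_k\leq\|\alpha_kI+q_j(rX_k)\|-\alpha_k+\eta\leq\|p_j(rX_k)\|-\alpha_j+3\eta.
\]
The class of $(X_k)$ in $\ell^\infty(B(\fH))/c_0(B(\fH))$ is dominated, so Lemma \ref{L:dominated}(ii) yields
\[
\limsup_k\|p_j(rX_k)\|\leq\alpha_j+1-\gamma.
\]
We conclude that $1\leq1-\gamma+3\eta$, which is absurd.
\end{proof}

When $\rho=0$, the previous lemma requires nilpotent approximants, and these are supplied by the coaction. Tensoring $t$ with a truncation gives a dominated nilpotent element which almost contains $t$ as a direct summand. We then shrink the complementary summand by a similarity of the type introduced by Rota \cite{rota1960}, chosen so as to preserve domination. Below, $\fQ\otimes\fK(\ell^2(\bN))$ is viewed inside the Calkin algebra of $\fH\otimes\ell^2(\bN)$.

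\begin{proposition}\label{P:path}
Assume that $\rho=0$. Then, there is a norm-continuous path $(x_s)_{s\geq0}$ of dominated elements of $\fQ\otimes\fK(\ell^2(\bN))$ such that
\[
x_0=0, \quad x_s^{\lceil s\rceil+1}=0 \quad\text{and}\quad \lim_{s\to\infty}x_s=t\otimes e.
\]
\end{proposition}
\begin{proof}
For $0<\eps\leq1$, put
\[
L=\sum_{l=0}^\infty\eps^{-2l}t^{*l}t^l \quad\text{and}\quad \kappa=\eps/\|L\|.
\]
The series converges locally uniformly in $\eps$ because $\rho=0$. We have $L\geq1$, $0<\kappa\leq 1$ and $t^*Lt\leq\eps^2L$.

Let $(R_s)$ be the path from Lemma \ref{L:shift}, and write $R_s=e+e^\perp R_se^\perp+E_s$. Since $\|E_s\|\to0$, we may let $\eps$ be a continuous function of $s$ which tends to $0$ so slowly that $\kappa^{-1/2}\|E_s\|\to0$. Define
\[
g=\kappa e+e^\perp, \quad \beta=1+\kappa^{-1/2}\|E_s\|, \quad G=1+L\otimes g
\]
and
\[
x_s=G^{1/2}(t\otimes\beta^{-1}R_s)G^{-1/2}.
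\]
This path is continuous and starts at $0$. The element $x_s$ belongs to the matrix corner on which $R_s$ is supported, and $x_s^{\lceil s\rceil+1}=0$.

We verify that $x_s$ is dominated. Both $R=\beta^{-1}R_s$ and $R'=g^{1/2}Rg^{-1/2}$ are contractions, so that $t\otimes R$ and $t\otimes R'$ are dominated by Lemma \ref{L:dominated}(i). The elements $b_l=\eps^{-l}t^l\otimes g^{1/2}$ satisfy
\[
G=1+\sum_{l=0}^\infty b_l^*b_l \quad\text{and}\quad b_l\,p(t\otimes R)=p(t\otimes R')\,b_l
\]
for every polynomial $p$. Consequently,
\[
p(t\otimes R)^*\,G\,p(t\otimes R)\leq\|p\|_\circ^2\,G,
\]
which says that $\|p(x_s)\|\leq\|p\|_\circ$.

It remains to compute the limit. We have $\beta\to1$ and
\[
G=(1+\kappa L)\otimes e+(1+L)\otimes e^\perp.
\]
Since $\|\kappa L\|=\eps\to0$, we see that $G^{1/2}(t\otimes e)G^{-1/2}\to t\otimes e$. Next, $t^*(1+L)t\leq2t^*Lt\leq2\eps^2(1+L)$, whence
\[
\|G^{1/2}(t\otimes e^\perp R_se^\perp)G^{-1/2}\|\leq\sqrt2\,\eps\to0.
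\]
Finally, $1\leq G\leq2/\kappa$, so that
\[
\|G^{1/2}(t\otimes E_s)G^{-1/2}\|\leq\sqrt2\,\|t\|\,\kappa^{-1/2}\|E_s\|\to0.
\]
Adding the three contributions shows that $x_s\to t\otimes e$.
\end{proof}

All the pieces are now in place.

\begin{theorem}\label{T:coaction}
Let $T\in B(\fH)$. Assume that $\dot T$ is not quasinilpotent, or that $T^*T+TT^*$ is not Fredholm. Then, there is a compact operator $K$ such that $\|p(T+K)\|\leq\max_{\zeta\in\bT}\|p(\zeta T)\|_e$ for every polynomial $p$.
\end{theorem}
\begin{proof}
If $\dot T$ is not quasinilpotent, put $t=\dot T$ and $y(s)=\frac{s}{1+s}t$, and let $\G$ be the set of strictly dominated operators.

Otherwise, $T^*T+TT^*$ is not Fredholm. Hence, there is an orthonormal sequence $(\xi_j)$, whose closed span has infinite codimension, such that $\sum_j(\|T\xi_j\|+\|T^*\xi_j\|)<\infty$. It follows that $T$ is unitarily equivalent to a compact perturbation of $T_0\otimes e$ for some $T_0\in B(\fH)$. In this case, put $t=\dot T_0$. This element is quasinilpotent, so that $\|p(t)\|\geq |p(0)|$ and $\|p(t)\|=\|p(T)\|_e$ for every polynomial $p$. Let $y(s)=\frac{s}{1+s}x_s$, where $(x_s)$ is as in Proposition \ref{P:path}, and let $\G$ be the set of strictly dominated nilpotent operators on $\fH\otimes\ell^2(\bN)$.

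In either case, $0\in\G$ is a lift of $y(0)$ and the closure of $\G$ consists of dominated operators. It therefore suffices to verify the hypothesis of Lemma \ref{L:iterate}. Let $a<b$ and let $X\in\G$ be a lift of $y(a)$. By Lemma \ref{L:dominated}(i), there is $0<r<1$ such that $X/r$ and $y(s)/r$ are dominated for all $a\leq s\leq b$.

In the second case, let $N\geq1$ be the least integer such that $X^N=0$ and $y(s)^N=0$ for all $a\leq s\leq b$. One of these elements has a non-zero power of order $N-1$, so domination forces $t^{N-1}\neq0$.

Lemma \ref{L:glue} now provides lifts $X_k$ of $y(b)$ which obey the required distance estimate and satisfy
\[
\limsup_k\|p(X_k/r)\|\leq\|p\|_\circ
\]
for every polynomial $p$. In the second case, they also satisfy $X_k^N=0$. By Lemma \ref{L:open}, the operator $X_k/\sqrt r$ is dominated for large $k$, and so $X_k\in\G$ for large $k$.
\end{proof}

\section{A single polynomial}\label{S:single}

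We close with Question \ref{Q:one}. In view of Subsection \ref{SS:paths}, the problem is to find a direction in the Calkin algebra along which the norm of $p$ decreases.

\begin{proposition}\label{P:descent}
Let $t$ be an element of a unital $\rC^*$-algebra $\fA$, and let $p$ be a non-constant polynomial with $\|p(t)\|=1$. Assume that the spectrum of $t$ contains no point $\lambda$ with $p'(\lambda)=0$ and $|p(\lambda)|=1$. Then, there is $a\in\fA$ such that $\|p(t+sa)\|<1$ for all small $s>0$.
\end{proposition}
\begin{proof}
Put $c=p(t)$, and let $D(a)$ be the derivative of $s\mapsto p(t+sa)$ at $s=0$. Let $\mathcal S$ be the set of states $\phi$ on $\fA$ with $\phi(c^*c)=1$. This set is non-empty, convex and weak-$*$ compact. We claim that there is $a\in\fA$ such that
\begin{equation}\label{Eq:descent}
\re\phi(c^*D(a))<0, \quad \phi\in\mathcal S.
\end{equation}
Such an element has the required property. Otherwise, there would be positive numbers $s_j\to0$ and states $\phi_j$ with
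\[
1\leq\phi_j(p(t+s_ja)^*p(t+s_ja))=\phi_j(c^*c)+2s_j\re\phi_j(c^*D(a))+O(s_j^2),
\]
and a cluster point of $(\phi_j)$ would violate \eqref{Eq:descent}.

Assume that the claim fails. By the Hahn--Banach theorem, there is $\phi\in\mathcal S$ such that $\phi(c^*D(a))=0$ for every $a\in\fA$. Let $\fA$ act on the GNS space of $\phi$, with cyclic unit vector $\xi$. Note that $c^*c\xi=\xi$. Since $D(tb-bt)=cb-bc$, we find
\[
\phi(c^*bc)=\phi(c^*cb)=\phi(b), \quad b\in\fA.
\]
Hence, the formula $Ub\xi=bc\xi$ defines an isometry $U$ commuting with $\fA$. It is unitary because $Uc^*\xi=\xi$.

The subspace $\fM=\ker(c-U)$ contains $\xi$ and is invariant for $t$, $U$ and $U^*$. The contraction $c$ is isometric on $\fM$, so that $c^*c=I$ on $\fM$, and thus $c^*=U^*$ on $\fM$. Let $\B\subset B(\fM)$ be the commutative closed unital algebra generated by the restrictions of $t$ and $U^*$. If $q$ is a polynomial and $n\in\bN$, then $a=c^{*n}q(t)$ leaves $\fM$ invariant and acts on it as $U^{*n}q(t)$. In particular, it commutes with $t$ on $\fM$, whence $D(a)\xi=p'(t)a\xi$. We infer that
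\begin{equation}\label{Eq:orth}
\langle p'(t)b\xi,c\xi\rangle=0, \quad b\in\B.
\end{equation}

Next, we show that $p'(t)|_\fM$ is invertible in $\B$. If $|p(\lambda)|\neq1$, then $(U-p(\lambda))|_\fM$ is invertible in $\B$ by a Neumann series. Since $z-\lambda$ divides $p(z)-p(\lambda)$, the same is true of $(t-\lambda)|_\fM$. Now let $\lambda$ be a zero of $p'$ with $|p(\lambda)|=1$. By assumption, $t-\lambda$ is invertible in $\fA$. By the open mapping theorem, there are $\lambda_j\to\lambda$ with $|p(\lambda_j)|>1$. Each $(t-\lambda_j)^{-1}$ is a limit of polynomials in $t$, and hence so is $(t-\lambda)^{-1}$. Thus, every linear factor of $p'(t)|_\fM$ is invertible in $\B$.

We may therefore take $b=(p'(t)|_\fM)^{-1}c|_\fM$ in \eqref{Eq:orth}. This gives $\|c\xi\|^2=0$, contrary to the fact that $\phi(c^*c)=1$.
\end{proof}

To start the lifting process, we use the spectral radius formula of Loring and Shulman \cite{LS2012}. It states that, for $Y\in B(\fH)$, the infimum of $\|S^{-1}YS\|$ over all invertible $S\in I+\fK$ equals the maximum of $\|Y\|_e$ and the spectral radius of $Y$.

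\begin{theorem}\label{T:single}
Let $T\in B(\fH)$ and let $p$ be a non-constant polynomial. Assume that the essential spectrum of $T$ contains no point $\lambda$ with $p'(\lambda)=0$ and $|p(\lambda)|=\|p(T)\|_e>0$. Then, there is a compact operator $K$ such that $\|p(T+K)\|=\|p(T)\|_e$.
\end{theorem}
\begin{proof}
If $p(T)$ is compact, this is Olsen's theorem \cite{olsen1971}. We may thus assume that $\|p(T)\|_e=1$. By Proposition \ref{P:descent}, there is $a\in\fQ$ such that the path
\[
y(s)=\dot T+\frac{a}{1+s}, \quad s\geq0
\]
satisfies $\|p(y(s))\|<1$ for all $s$. Let $\G=\{X\in B(\fH):\|p(X)\|<1\}$.

We check that $\G$ contains a lift of $y(0)$. Let $Y$ be any lift. Since $\|p(Y)\|_e<1$, the part of the spectrum of $p(Y)$ outside the open unit disc consists of finitely many isolated points, and the corresponding Riesz idempotent $E$ has finite rank and commutes with $Y$. If $\lambda$ is a zero of $p$, then $Y'=Y(I-E)+\lambda E$ is a lift of $y(0)$, and $p(Y')=p(Y)(I-E)$ has spectral radius less than $1$. By the formula quoted above, $S^{-1}Y'S\in\G$ for some invertible $S\in I+\fK$.

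The remaining hypothesis of Lemma \ref{L:iterate} follows at once from Lemma \ref{L:glue}. We obtain a lift $X$ of $\dot T$ with $\|p(X)\|\leq1$, and we may take $K=X-T$.
\end{proof}

\end{document}
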